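\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\cqfd}{\hfill$\Box$\medskip}

\begin{document}

\title{Homoclinic loops and the real entropy of area-preserving automorphisms of algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether an automorphism of a real algebraic surface that is chaotic on the complex points must be chaotic on the real points. For an area-preserving automorphism without periodic curves, we prove that the entropy on an invariant real sphere is positive if and only if the sphere contains at least three periodic points. No genericity or nondegeneracy is assumed. In particular, every pseudo-Anosov class has positive entropy on every smooth $SU(2)$ character variety of the punctured torus. The proof measures no splitting of separatrices: conservation of area forces a separatrix to come back, after any number of loops, and to cross its neighbour. On tori the answer is negative. With a KAM theorem we construct a real projective K3 surface and an automorphism of positive entropy whose real locus is nonempty, has zero entropy and lies in the Fatou set. Thus rotation domains exist on projective K3 surfaces.
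\end{abstract}

\section{Introduction}

This paper is concerned with the dynamics of a real automorphism $f$ of a smooth real algebraic surface $X$ on the set $X(\R)$ of real points. When $X$ is projective, the topological entropy of $f$ on $X(\C)$ is the logarithm of the spectral radius of $f^*$ on $H^2(X(\C),\R)$, by the theorems of Gromov and Yomdin. There is no such formula on $X(\R)$. On a component which is a sphere, homology and homotopy give no lower bound at all.

Two lines of earlier work are relevant: the comparison between real and complex entropy (part \ref{Intro1}), and the construction of homoclinic orbits for conservative systems (part \ref{Intro2}).

\subsection{Real and complex entropy}\label{Intro1}

The main area-preserving examples are K3 surfaces, character varieties and H\'enon maps. The following questions come from the work of McMullen \cite{Mc}, Moncet \cite{Mo1,Mo2} and Cantat \cite{Ca2}.
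\begin{description}
\item[(Q1)] If $f$ has positive entropy on $X(\C)$ and $X(\R)\neq\emptyset$, must $f$ have positive entropy on $X(\R)$? If not, when does it?
\item[(Q2)] Can an automorphism of positive entropy of a \emph{projective} K3 surface have a nonempty Fatou set?
\end{description}
The Fatou set is the largest open set on which the iterates $f^n$, $n\in\Z$, are locally equicontinuous.

McMullen constructed Siegel discs on K3 surfaces and showed that they cannot occur on projective ones. Moncet showed that the real entropy of a K3 automorphism can be an arbitrarily small fraction of its complex entropy \cite{Mo1}. With a KAM theorem, he also found \emph{birational} maps of $\PP^1\times\PP^1$ whose real locus lies in the Fatou set \cite{Mo2}. Filip and Tosatti \cite{FT} found canonical currents without full support on projective K3 surfaces. In the other direction, Cantat \cite{Ca1} determined when the real entropy on character varieties is maximal, and Cohen \cite{Co} gave a computer-assisted lower bound for one real K3 sphere. To our knowledge, (Q1) for K3 surfaces and (Q2) have remained open.

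\subsection{Homoclinic orbits of conservative systems}\label{Intro2}

By Katok's theorem \cite{Ka}, positive entropy for a smooth surface diffeomorphism amounts to a transverse homoclinic orbit. For \emph{generic} area-preserving maps such orbits exist near elliptic points \cite{Ze} and for all hyperbolic periodic points \cite{Pi,Ol,LS}; see \cite{BFLS} for generic analytic billiards. These theorems do not apply to algebraic automorphisms, which come in finite-dimensional families. For a given map one usually computes the splitting of the separatrices, which is often exponentially small; see for instance \cite{BGM}.

J\'ez\'equel, Bernard and Lombardi \cite{JBL} avoid this computation near a $0^2i\omega$ resonance by letting the unstable manifold make as many loops as it needs. A KAM curve confines the loops to a region of finite area, two discs of equal area cannot be strictly nested, and an intersection follows. This is the idea we use.

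For the branches of a saddle, the area argument is carried out with prime ends. In that form it is due to Mather \cite{Ma} and Oliveira \cite{Ol}; see also \cite{XZ}. Oliveira and Contreras \cite{OC,CO} removed the assumption that elliptic points are stable. We shall need a version which allows all the degenerate fixed points of analytic maps. The general structure of zero entropy maps of the sphere was described by Franks and Handel \cite{FH}; we do not use it.

\subsection{Real entropy on spheres and on tori}

Let $X$ be a smooth quasi-projective surface over $\R$, let $f$ be an automorphism defined over $\R$, and let $S\subset X(\R)$ be a compact $f$-invariant surface. We make two hypotheses:
\begin{equation}\tag{H1}
f \text{ preserves a real analytic area form on a neighbourhood of } S \text{ in } X(\R),
\end{equation}
\begin{equation}\tag{H2}
\text{no $f$-periodic algebraic curve of } X(\C) \text{ meets } S.
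\end{equation}
Hypothesis (H2) excludes algebraically integrable maps.

On a K3 surface, $f^2$ always satisfies (H1). If moreover $f$ has positive complex entropy, its periodic curves are finitely many smooth rational curves \cite{Ca2}. So (H2) is automatic when there are no such curves, as on a very general surface of degree $(2,2,2)$ in $(\PP^1)^3$.

\begin{thm}\label{TH1}
Assume (H1), (H2) and that $S$ is a sphere. Then $\htop(f|_S)>0$ if and only if $f$ has at least three periodic points in $S$. Moreover, the stable and unstable manifolds of every hyperbolic periodic point of $S$ cross at a homoclinic point.
\end{thm}

For $-2<k<2$, the surface $M_k=\{x^2+y^2+z^2-xyz-2=k\}$ is smooth. Its real locus has one compact component $S_k=M_k(\R)\cap[-2,2]^3$, which is a sphere. This is the variety of $SU(2)$ characters of the punctured torus with boundary trace $k$, and the mapping class group acts on it by area-preserving polynomial maps \cite{Go}.

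\begin{cor}\label{COR}
\begin{enumerate}
\item Every pseudo-Anosov class has positive entropy on $S_k$, for every $k\in(-2,2)$.
\item Let $q\in X(\R)$ be an elliptic periodic point with irrational rotation number. Assume that (H1) and (H2) hold near its orbit. Then either $q$ is formally linearizable, or every neighbourhood of $q$ contains a horseshoe of an iterate of $f$.
\end{enumerate}
\end{cor}

Part (ii) is Zehnder's conclusion without genericity. It holds on components of any genus, compact or not. It applies for instance to all compositions of H\'enon maps with Jacobian $1$, since these have no periodic curves \cite{BS}.

Without periodic points the conclusion of Theorem \ref{TH1} can fail, at least on tori. The next theorem answers the first part of (Q1) negatively and (Q2) positively.

\begin{thm}\label{TH2}
There exist a smooth real K3 surface $X\subset(\PP^1)^3$ and a real automorphism $f$ of $X$ such that
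\begin{enumerate}
\item $f$ has positive entropy on $X(\C)$;
\item $X(\R)$ consists of two tori, and on each of them $f$ is analytically conjugate to a Diophantine translation. In particular $\htop(f|_{X(\R)})=0$;
\item each torus has an invariant neighbourhood in $X(\C)$ on which $f$ is holomorphically conjugate to a rotation of a product of two annuli. In particular $X(\R)$ lies in the Fatou set.
\end{enumerate}
\end{thm}

Two points are left open. We do not know whether a sphere with only two periodic points can occur under (H1) and (H2). In positive genus we obtain the sufficient condition of Corollary \ref{COR} (ii), but no characterization of positive entropy.

The proof of Theorem \ref{TH1} has three ingredients. The first is a description of degenerate fixed points, based on \cite{DRR}. The second is Ushiki's argument \cite{Us} against saddle connections, which we extend to those points. The third, which produces the homoclinic orbits, is the area argument. Theorem \ref{TH2} uses a KAM theorem and conservation of area, but no loops. The plan of degenerating the surface and of linearizing on a real torus is Moncet's. What we add is a family in which two independent angles can be adjusted.

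\subsection{Plan of the paper}

Section \ref{Structure} proves the results above from six propositions. These are established in Sections \ref{SecLocal} to \ref{SecK3} and in Appendix \ref{App}.

\subsubsection*{List of notations}
\begin{tabular}{ll}
$F$ & an iterate of $f$, or a homeomorphism satisfying (T) of part \ref{SubReturn}\\
$|A|$ & the area of a set $A$\\
$\xi$ & the complex parametrization of a branch (Proposition \ref{PropLocal})\\
$X_{\alpha,\eps}$, $g_1$, $g_2$ & the K3 surfaces and automorphisms of part \ref{SubK3}
\end{tabular}

\section{Structure of the proofs}\label{Structure}

\subsection{Centres and saddles}

\begin{defi}\label{DefCS}
Let $q$ be an isolated fixed point of an orientation-preserving surface homeomorphism $F$.

The point $q$ is a \textbf{centre} if every neighbourhood of $q$ contains an open annulus $\mathcal A\simeq\R/\Z\times(-1,1)$ surrounding $q$, with angular coordinate $\theta$ and core curve $C$, such that for some $n\geq1$
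\[
F^j(C)\subset\mathcal A\quad(0\le j\le n),\qquad
{\rm dist}\big(\theta(Fz),\theta(z)\big)>\frac1n\quad\text{on }\bigcup_{0\le j<n}F^j(C).
\]

The point $q$ is a \textbf{saddle} if it has a neighbourhood made of $2m\geq2$ closed sectors, glued cyclically along their sides. Each sector has a topological chart $[0,2]^2$, centred at $q$, in which $F(x,y)=(2x,y/2)$ for $x\le1$, and adjacent charts agree on their common side. The union of the iterates of a side $\{y=0,\ x>0\}$ is an \textbf{unstable branch}. That of a side $\{x=0,\ y>0\}$ is a \textbf{stable branch}.
\end{defi}

A centre has fixed point index $1$. Indeed, in a chart where $\theta$ is the polar angle, the vector $F(z)-z$ is never radial on $C$.

\begin{prop}\label{PropLocal}
Assume (H1) and (H2), and let $F$ be an iterate of $f$. Every fixed point $q\in S$ of $F$ is isolated, and is a centre or a saddle. Each branch of a saddle $q$ is the image of a real interval under an injective holomorphic immersion $\xi:\C\to X(\C)$ of one of two kinds:
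\begin{description}
\item[(a)] $F(\xi(t))=\xi(\lambda t)$, with $0<\lambda<1$ for a stable branch and $\lambda>1$ for an unstable one;
\item[(b)] $F(\xi(t))=\xi(t+1)$, and $\xi(t)\to q$ as $|t|\to\infty$ in any right half-plane for a stable branch, in any left half-plane for an unstable one.
\end{description}
\end{prop}

The proof is in Section \ref{SecLocal}. The parametrizations serve only to exclude connections, which is done in Section \ref{SecConn}.

\begin{prop}\label{PropConn}
Under the same hypotheses, a compact arc of a stable branch and a compact arc of an unstable branch, of the same saddle or not, have finitely many common points.
\end{prop}

At each common point, the unstable branch therefore either stays on one side of the stable one or changes side. In the second case we say that they \emph{cross}.

\subsection{Return of the branches}\label{SubReturn}

The rest of the argument is topological. Its setting is the following.
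\begin{description}
\item[(T)] $F$ is an orientation-preserving homeomorphism of the sphere. It preserves a finite measure, called area, which is positive on nonempty open sets. It has finitely many fixed points, each a centre or a saddle, and the conclusion of Proposition \ref{PropConn} holds.
\end{description}

\begin{prop}\label{PropReturn}
Assume (T). Let $L$ be a branch of a saddle and $\Sigma$ a sector adjacent to $L$. Then $L$ meets the square $(0,\eps)^2$ of $\Sigma$ for every $\eps>0$.
\end{prop}

This is the central step, proved in Section \ref{SecReturn}. It gives no bound on the number of loops that $L$ makes before it comes back, and none is needed for the next statement, proved in Section \ref{SecCross}.

\begin{prop}\label{PropCross}
Assume (T) and that $F$ has a saddle. Then the two branches bounding any sector cross, and $\htop(F)>0$.
\end{prop}

\subsection{Proof of Theorem \ref{TH1} and of Corollary \ref{COR}}

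\textbf{Theorem \ref{TH1}.} By Propositions \ref{PropLocal} and \ref{PropConn}, every iterate $F$ of $f|_S$ satisfies (T). Suppose that $f$ has three periodic points, and choose $F$ fixing them. The indices of the fixed points of $F$ add up to $2$, so these points are not all centres. Proposition \ref{PropCross} gives $\htop(f|_S)>0$. Conversely, positive entropy implies infinitely many periodic points \cite{Ka}. Finally, a hyperbolic periodic point is a saddle of some iterate, and Proposition \ref{PropCross} applies to it. \cqfd

\noindent\textbf{Corollary \ref{COR} (i).} A pseudo-Anosov class preserves no algebraic curve of $M_k$ \cite[\S3]{Ca1}. The same is true of its powers, so (H2) holds. The action of the mapping class group is generated by $(x,y,z)\mapsto(x,z,xz-y)$ and $(x,y,z)\mapsto(z,y,yz-x)$. These maps permute the six points where $S_k$ meets the coordinate axes. These points are thus periodic, and Theorem \ref{TH1} applies. \cqfd

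\noindent\textbf{Corollary \ref{COR} (ii).} As in \cite{JBL}, we confine the loops with a KAM curve. We may assume that $q$ is fixed. If it is not formally linearizable, one of its Birkhoff coefficients is nonzero. By the theorems of Moser and Birkhoff \cite{SM}, $q$ then lies in arbitrarily small invariant closed discs $D$, on whose boundary $f$ is conjugate to an irrational rotation, and $q$ is a limit of other periodic points.

Glue to $D$ a second disc carrying this rigid rotation. We obtain a homeomorphism of the sphere with one new periodic point, which is a centre of every iterate. By Propositions \ref{PropLocal} and \ref{PropConn} with $S=D$, all iterates satisfy (T). There are at least three periodic points, so the entropy is positive as above. It is carried by $D$, and Katok's theorem gives a horseshoe in any neighbourhood of $D$. \cqfd

\subsection{A family of K3 surfaces and a KAM theorem: proof of Theorem \ref{TH2}}\label{SubK3}

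Endow $\PP^1$ with the real structure $x\mapsto1/\bar x$, which is isomorphic to the usual one. The real points of $(\PP^1)^3$ are then the $(x,y,z)=(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3})$ with $\theta_j\in\R$. For $\alpha=(\alpha_1,\alpha_2)\in(0,\pi)^2$ and $\eps\in\R$, let $X_{\alpha,\eps}$ be the real surface of degree $(2,2,2)$ defined by
\begin{equation}\label{EqK3}
\Phi:=\sin(\theta_1+\theta_2+\theta_3)-\eps\,(\cos\theta_1-\cos\alpha_1)(\cos\theta_2-\cos\alpha_2)\cos\theta_3=0 .
\end{equation}

\begin{prop}\label{PropK3}
Let $\alpha$ range in a compact subset of $(0,\pi)^2$ and let $\eps>0$ be small enough. Then $X_{\alpha,\eps}$ is a smooth K3 surface. Its real locus consists of two tori $T_+$ and $T_-$, each parametrized by $\theta=(\theta_1,\theta_2)$. It has real automorphisms $g_1,g_2$ and a real involution $\iota$ such that
\begin{enumerate}
\item $g_j$ preserves the fibre class $e_j$ of a genus one fibration, and $e_1\cdot e_2=2$;
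\item $\iota$ exchanges $T_+$ and $T_-$, and $\iota g_j\iota=g_j^{-1}$;
\item $g_1$ and $g_2$ preserve $T_+$ and an area form $m$ of total mass $1$ on it. On $T_+$ they have lifts
\[
\tilde g_1(\theta)=\theta+(2\alpha_1,0)+O(\eps),\qquad \tilde g_2(\theta)=\theta+(0,2\alpha_2)+O(\eps),
\]
holomorphic and with uniform remainders on $|{\rm Im}\,\theta|<1$. These lifts and $m$ depend continuously on $\alpha$.
\end{enumerate}
\end{prop}

\begin{prop}\label{PropLox}
There is an integer $N\geq1$ with the following property. If $g_1,g_2$ are automorphisms of infinite order of a projective K3 surface and satisfy (i) above, then $g_1^Ng_2^N$ has positive entropy.
\end{prop}

The proofs are in Section \ref{SecK3} and Appendix \ref{App}. It matters that $N$ does not depend on the surface.

We write $R_\rho$ for the translation by $\rho\in\R^2$. We call $\rho$ Diophantine if there are $c,\tau>0$ such that ${\rm dist}(\langle l,\rho\rangle,2\pi\Z)\geq c|l|^{-\tau}$ for all $l\in\Z^2\setminus\{0\}$. We use the normal form theorem of Arnold and Moser; see the appendix of \cite{He}.

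\begin{thm}[KAM theorem]\label{KAM}
Let $\rho$ be Diophantine. There is $\delta>0$ with the following property. Let $G=R_\rho+u$, where $u$ is real on $\R^2$, $2\pi\Z^2$-periodic, holomorphic and bounded by $\delta$ on $|{\rm Im}\,\theta|<\frac12$. Then
\[
G=R_\lambda\circ h\circ R_\rho\circ h^{-1},
\]
where $\lambda\in\R^2$ and $h$ is a real analytic diffeomorphism of $\R^2$ such that $h-{\rm id}$ is periodic and $\|Dh^{-1}-I\|\le\frac12$.
\end{thm}

\noindent\textbf{Proof of Theorem \ref{TH2}.} Choose $\alpha^0\in(0,\pi)^2$ such that $\rho=2N\alpha^0$ is Diophantine, and a closed disc $\Delta\subset(0,\pi)^2$ centred at $\alpha^0$. Put $f=g_1^Ng_2^N$ and $G=\tilde g_1^N\tilde g_2^N$.

\textbf{Step 1. Choice of $\alpha$.} The mean displacement $r(\alpha)=\int(G-{\rm id})\,dm$ is continuous on $\Delta$ and equals $2N\alpha+O(\eps)$. For small $\eps$, the map $\alpha\mapsto\alpha-(r(\alpha)-\rho)/2N$ sends $\Delta$ into itself. By Brouwer's theorem there is $\alpha=\alpha^0+O(\eps)$ with $r(\alpha)=\rho$. For this value $G=R_\rho+O(\eps)$ on $|{\rm Im}\,\theta|<\frac12$, so Theorem \ref{KAM} applies when $\eps$ is small.

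\textbf{Step 2. Conservation of area gives $\lambda=0$.} This observation is due to Herman. With $w=hR_\rho h^{-1}(\theta)$ we have
\[
h^{-1}(G(\theta))-h^{-1}(\theta)=\rho+\big(h^{-1}(w+\lambda)-h^{-1}(w)\big).
\]
Since $h^{-1}-{\rm id}$ is periodic and $m$ is invariant, the left side has mean $r(\alpha)=\rho$. The last bracket thus has mean zero, while it stays within $|\lambda|/2$ of $\lambda$. Hence $\lambda=0$, and $f|_{T_+}$ is analytically conjugate to $R_\rho$.

\textbf{Step 3. Conclusion.} We have $\iota f\iota=g_1^{-N}f^{-1}g_1^{N}$, so $f|_{T_-}$ is conjugate to $R_{-\rho}$. This proves (ii). For small $s$, each conjugacy extends to a holomorphic embedding of $\{|{\rm Im}\,\theta_1|<s,\ |{\rm Im}\,\theta_2|<s\}/2\pi\Z^2$ into $X(\C)$. This product of annuli is invariant under real translations, and (iii) follows by analytic continuation.

Mean displacement is additive under composition, $g_1$ preserves $\theta_2$, and $g_2$ preserves $\theta_1$ (see Section \ref{SecK3}). So the mean displacements of $\tilde g_1$ and $\tilde g_2$ are $(\rho_1/N,0)$ and $(0,\rho_2/N)$. Neither lies in $2\pi\mathbb Q^2$. Hence $g_1$ and $g_2$ have infinite order, and Proposition \ref{PropLox} gives (i). \cqfd

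\section{Local dynamics: proof of Proposition \ref{PropLocal}}\label{SecLocal}

The fixed set of $F$ is algebraic, so by (H2) the point $q$ is an isolated fixed point in $X(\C)$. Take real analytic Darboux coordinates $z$ centred at $q$. The letters $c,C$ denote positive constants.

\medskip\noindent\textbf{Step 1. The cases where $1$ is not an eigenvalue.}
Suppose that $DF(q)$ has no positive eigenvalue. Then near $q$ the map $F$ changes the polar angle by an amount bounded away from $0$ in $\R/\Z$, so $q$ is a centre. Suppose next that the eigenvalues are positive and distinct. Then $q$ is a saddle by the Hartman--Grobman theorem, and the linearizing parametrizations of the complex stable and unstable manifolds are of kind (a).

From now on $DF(q)$ is unipotent. By \L ojasiewicz's inequality there is an integer $\mu\geq1$ such that $|F(z)-z|\geq c|z|^\mu$ near $0$ in $\C^2$. The formal logarithm of $F$ is a real formal Hamiltonian vector field with nilpotent linear part. Let $Y$ be a truncation of it, $H$ the polynomial Hamiltonian of $Y$ with $H(0)=0$, and $\phi$ the time-one map of $Y$. If the order of truncation is high enough, then
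\begin{equation}\label{EqApprox}
|F(z)-\phi(z)|\le C|z|^{20\mu^2},\qquad |Y(z)|\geq c|z|^\mu .
\end{equation}

\medskip\noindent\textbf{Step 2. If $0$ is an isolated real zero of $H$, then $q$ is a centre.}
Say that $H>0$ off $0$. Following the gradient downwards from $z$ over a length $|z|/2$ gives $H(z)\geq c|z|^{\mu+1}$. Also $H(z)\le|z|$. So for small $h>0$, on $\{h/2\le H\le2h\}$,
\[
|Y|\geq ch^\mu,\qquad |F-\phi|\le Ch^{10\mu}.
\]
The level $C_h=\{H=h\}$ near $0$ is a periodic orbit of $Y$ surrounding $0$. It has a tubular neighbourhood $\mathcal A$ of width $ch^\mu$. Being algebraic of fixed degree, it has bounded length, so its period satisfies $P_h\le Ch^{-\mu}$. Moreover $P_h\to\infty$ as $h\to0$, because the Lipschitz constant of $Y$ near $0$ is arbitrarily small in suitable linear coordinates.

For $z\in\mathcal A$, let $\theta(z)\in\R/\Z$ be the time coordinate of the nearest point of $C_h$, divided by $P_h$. Put $n=\lceil h^{-2\mu}\rceil$. During $n$ steps, an orbit of $F$ starting on $C_h$ satisfies $|H-h|\le Ch^{8\mu}$, so it stays within $Ch^{7\mu}$ of $C_h$. Each step therefore changes $\theta$ by $(1+o(1))/P_h$. For small $h$ this lies between $1/n$ and $1/2$, as required.

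\medskip\noindent\textbf{Step 3. Otherwise $q$ is a saddle.}
The real set $\{H=0\}\setminus\{0\}$ now consists of $2m\geq2$ half-branches. They are orbits of $Y$, alternately incoming and outgoing, since $H$ changes sign across each of them. No other orbit tends to $0$, so the sectors between them are hyperbolic.

We use the following result of Dumortier, Rodrigues and Roussarie \cite{DRR}. \emph{Let $F$ be a smooth planar germ with unipotent linear part and $|F(z)-z|\geq c|z|^\mu$, and let $Y$ be a sufficiently high truncation of its formal logarithm. If some orbit of $Y$ tends to $0$ with a limiting direction, then $F$ is topologically conjugate to the time-one map of $Y$.} It thus suffices to find the charts of Definition \ref{DefCS} for $\phi$.

Choose a line segment transverse to each half-branch. In a sector, let $T(h)$ be the transit time between the two segments along $\{|H|=h\}$. It tends to $+\infty$ as $h\to0$. It is an Abelian integral, so it has a convergent expansion in fractional powers of $h$ and in $\log h$, and is strictly monotone for small $h$. Send this orbit, respecting time, to the orbit $xy=2^{-T(h)}$ of the flow $(2^tx,2^{-t}y)$, run from $y=1$ to $x=1$. This map extends to a conjugacy on the closed sector near $0$, and the conjugacies of adjacent sectors agree on their common side. A common rescaling gives the charts.

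\medskip\noindent\textbf{Step 4. The linearized equation along a half-branch.}
We treat an incoming half-branch; for outgoing ones, replace $F$ by $F^{-1}$ and $t$ by $-t$. In a Puiseux parameter $s>0$ the field $Y$ reads $\dot s=-as^{\nu+1}+\cdots$, with $a>0$ and $\nu\geq1$. So the half-branch is a solution $z_0(t)$ which is holomorphic on a half-plane $\Pi=\{{\rm Re}\,t>R\}$. There is $\kappa>0$ such that, as $|t|\to\infty$ in $\Pi$,
\[
z_0(t)\sim t^{-\kappa}v_0,\qquad \dot z_0(t)\sim-\kappa t^{-\kappa-1}v_0 ,
\]
where we may assume that the first component of $v_0\in\R^2$ is nonzero. Put $\delta=\delta(t)=|t|^{-\kappa}$. By \eqref{EqApprox} we have $\kappa+1\le\kappa\mu$, so $\delta^\mu\le|t|^{-1}$.

The matrix $A=DY(z_0)$ is bounded and has trace zero, and $u=\dot z_0$ solves $\dot u=Au$. Put $b=(0,1/u_1)$, so that $\det(u,b)=1$ and $|b|+|\dot b|\le C\delta^{-\mu}$. The vector $Ab-\dot b$ is parallel to $u$; write it as $\dot\beta u$. Then $b+\beta u$ is a second solution, and $|\beta|\le C|t|\delta^{-2\mu}$. We obtain a fundamental matrix $M$, real for real $t$, such that
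\[
\det M=1,\qquad \|M^{\pm1}\|\le C\delta^{-3\mu},\qquad D\phi(z_0(t))M(t)=M(t+1).
\]

\medskip\noindent\textbf{Step 5. Construction of $\xi$.}
With $\xi=z_0+Mv$, the equation $\xi(t+1)=F(\xi(t))$ becomes $v(t+1)-v(t)=\mathcal N(t,v(t))$, where
\[
\mathcal N(t,v)=M(t+1)^{-1}\big[F(z_0+Mv)-\phi(z_0)-D\phi(z_0)Mv\big].
\]
For $|v|\le2\delta^{11\mu}$, Taylor's formula and \eqref{EqApprox} give
\[
|\mathcal N|\le C\delta^{13\mu}\le C|t|^{-2}\delta^{11\mu}.
\]
By Cauchy's estimate, $\mathcal N(t,\cdot)$ is $C|t|^{-2}$-Lipschitz on $|v|\le\delta^{11\mu}$. In $\Pi$ we have $\delta(t+j)\le\delta(t)$ and $\sum_{j\geq0}|t+j|^{-2}\le2/R$. So for large $R$ the map
\[
v\longmapsto-\sum_{j\geq0}\mathcal N\big(t+j,v(t+j)\big)
\]
is a contraction of the set of holomorphic $v$ with $|v|\le\delta^{11\mu}$, for the corresponding weighted norm. Its fixed point is real for real $t$ and gives $\xi=z_0+O(\delta^{8\mu})$. The formula $\xi(t)=F^{-j}(\xi(t+j))$ extends $\xi$ to $\C$, with the limit required in (b).

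By Cauchy's estimate, $\dot\xi_1(t+j)/\dot\xi_1(j)\to1$ as $j\to\infty$, uniformly for $t$ in any disc. So $\xi(\cdot+j)$ is an injective immersion on that disc for large $j$, and the same follows for $\xi$.

For large real $t$, the point $\xi(t)$ lies in the local stable set of $q$, hence on one stable side. By invariance $\xi(\R)$ is the whole branch. By \eqref{EqApprox}, a point $z$ of one half-branch of $\{H=0\}$ is at distance at least $c|z|^\mu$ from the others. Since $\xi-z_0=O(|z_0|^{8\mu})$, different half-branches give different branches of $F$. We have therefore obtained all $2m$ of them. \cqfd

\section{Absence of connections: proof of Proposition \ref{PropConn}}\label{SecConn}

Let $\xi^s$ and $\xi^u$ parametrize the two branches. Let $O$ be the set of $(s,t)\in\C^2$ such that $\xi^s$ at $s$ and $\xi^u$ at $t$ define the same germ of curve. Two distinct germs of smooth complex curves meet only at an isolated point. Hence $O$ is closed, and it is nonempty if the proposition fails. Since $\xi^s$ and $\xi^u$ are injective immersions, $O$ is the graph of a biholomorphism between two open subsets of $\C$.

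Glue two copies of $\C$ along this graph. We obtain a connected Riemann surface $\mathcal R$, which is Hausdorff because $O$ is closed, and a holomorphic map $\mathcal R\to X(\C)$ with $F$-invariant image. By uniformization, a connected Riemann surface containing a copy of $\C$ is either $\PP^1$ or that copy itself.

If $\mathcal R=\PP^1$, its image is an invariant algebraic curve meeting $S$. This contradicts (H2).

Otherwise both copies fill $\mathcal R$, and the gluing map is an affine conjugacy between the two models of $F$. A contraction, a dilation and a translation are pairwise non-conjugate. So both parametrizations are of kind (b), and $\xi^u(t)=\xi^s(t+t_0)$ for some $t_0\in\C$. Then $\xi^s$ has a limit at infinity in every right half-plane and in every left half-plane. The two limits agree, since such half-planes overlap. Thus $\xi^s$ extends holomorphically to $\PP^1$, which again contradicts (H2). \cqfd

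\section{The area argument: proof of Proposition \ref{PropReturn}}\label{SecReturn}

We follow the scheme of \cite{Ma,Ol}; the curves of Step 4 appear in \cite{XZ}, and Step 3 adapts \cite{OC}. For prime ends we refer to \cite{Po}. We begin with Oliveira's accumulation lemma.

\begin{lem}\label{LemAcc}
Let $K$ be an invariant compact connected set. A branch $B$ which meets $K$ is contained in $K$.
\end{lem}

\noindent\textbf{Proof.} Otherwise, by invariance, $B\setminus K$ has a component $\sigma$ which is an arc with both ends in $B\cap K$. It is a cross-cut of a component $V$ of the complement of $K$. Since $V$ is a disc, $\sigma$ divides it into two parts, both of area at least some $a>0$. The total area is finite, so $F^k(V)=V$ for some $k\geq1$.

Choose a compact connected set $Q\subset V$ with $|V\setminus Q|<a$. In one direction of time, the cross-cuts $F^{kn}(\sigma)$ shrink to a point, so one of them misses $Q$. One of the two parts it determines then has area less than $a$. This contradicts the conservation of area. \cqfd

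We prove the proposition for an unstable branch $L$ of a saddle $p$; the stable case is symmetric. Suppose that $L$ misses the square $(0,\eps)^2$ of $\Sigma$, and put $K=\overline L$.

\medskip\noindent\textbf{Step 1. A fixed prime end.}
The square lies in a component $U$ of the complement of $K$. This component is a disc, and it is invariant because the square meets its image. Iterating the square shows that every point of $L$ has a half-neighbourhood in $U$ on the side of $\Sigma$. So $L$ embeds as an invariant open arc $\hat L$ in the circle of prime ends of $U$. The end $e$ of $\hat L$ which is reached by going to infinity along $L$ is a fixed prime end.

\medskip\noindent\textbf{Step 2. Regions of equal area are not nested.}
Fix a compact connected set $Q\subset U$ with $|Q|>|U|/2$. For a cross-cut $\gamma$ of $U$ disjoint from $Q$, let $U_\gamma$ be the component of $U\setminus\gamma$ which does not contain $Q$. We say that $\gamma$ \emph{cuts off $e$} if $U_\gamma$ contains all points of $U$ close to $e$ in the prime end compactification. We claim that in this case
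\begin{equation}\label{EqMeet}
F^j(\gamma)\cap\gamma\neq\emptyset\qquad\text{for all }j\in\Z .
\end{equation}
Indeed, $U_\gamma$ and $F^j(U_\gamma)$ meet near $e$. They do not cover $U$, because each has area less than $|U|/2$. If the two cross-cuts were disjoint, one of these regions would thus contain the other, with a nonempty open set in the difference. This is impossible, since their areas are equal.

We also use the following remark.
\begin{description}
\item[$(*)$] If $\gamma'$ cuts off $e$, and a Jordan curve $C$ meets $K$ and separates $\gamma'$ from $Q$, then some component of $C\cap U$ cuts off $e$.
\end{description}
Indeed, $U$ is simply connected, so a single component $\gamma$ of $C\cap U$ separates $\gamma'$ from $Q$ in $U$. Then $U_\gamma\supset U_{\gamma'}$.

By the definition of a prime end, there are cross-cuts which cut off $e$ and shrink to a point $q\in K$. By \eqref{EqMeet}, $q$ is fixed. By $(*)$, every small Jordan curve surrounding $q$ contains a cross-cut which cuts off $e$.

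\medskip\noindent\textbf{Step 3. The point $q$ is not a centre.}
Otherwise take $\mathcal A$, $\theta$, $C$ and $n$ as in Definition \ref{DefCS}, with $\mathcal A$ small. Let $\gamma\subset C$ cut off $e$. By \eqref{EqMeet}, the arcs $\gamma,\dots,F^n(\gamma)$ lie in one component of $U\cap\mathcal A$. On this component $\theta$ has a real lift $\tilde\theta$, because a loop in $U$ which is essential in $\mathcal A$ would disconnect $K$.

On the connected set $\bigcup_{0\le j<n}F^j(\gamma)$, the function $\tilde\theta\circ F-\tilde\theta$ has modulus greater than $1/n$, hence constant sign. So $|\tilde\theta(F^nw)-\tilde\theta(w)|>1$ for all $w\in\gamma$. By \eqref{EqMeet} we can choose $w\in\gamma$ with $F^nw\in\gamma$. This is a contradiction, since $\gamma$ is a proper arc of $C$.

\medskip\noindent\textbf{Step 4. The point $q$ is not a saddle.}
Suppose it is. Let $C_r$ be the Jordan curve formed by the arcs $c_r=\{\max(x,y)=r\}$ of the sectors of $q$. For each small $r$, choose $\gamma_r\subset C_r$ cutting off $e$. The diameter of $\gamma_r$ tends to $0$ with $r$, so $U_{\gamma_r}$ shrinks to $e$ in the prime end compactification. Hence, for small $r$, one endpoint $a_r$ of $\gamma_r$ belongs to $L$, and $a_r$ goes to infinity along $L$ as $r\to0$.

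We claim that $a_r$ lies on a side of a sector for all small $r$. If not, there is a sequence $r_n\to0$ with all $a_{r_n}$ in the interior of one sector $\Sigma'$. The orbits of these points accumulate on both branches bounding $\Sigma'$. By Lemma \ref{LemAcc} these branches lie in $K$, so $\gamma_{r_n}$ lies in the interior of $\Sigma'$.

Let now $r$ be any small number. The boundary of the square $[0,r]^2$ of $\Sigma'$ separates $Q$ from $\gamma_{r_n}$ for large $n$, and it meets $U$ only along $c_r$. By $(*)$, a component $\gamma$ of $c_r\cap U$ cuts off $e$. The only common point of $c_r$ and $F(c_r)$ is $(r,r/2)=F(r/2,r)$. By \eqref{EqMeet}, $\gamma$ therefore contains the arc of $c_r$ from $(r/2,r)$ to $(r,r/2)$.

As $r$ varies, these arcs fill the cone $\frac12\le y/x\le2$ near $q$. Every orbit in $\Sigma'$ with $xy>0$ small passes through this part of the cone. So $a_{r_n}\in U$ for large $n$, whereas $a_{r_n}\in K$. This proves the claim.

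The points $a_r$ are distinct, and uncountably many of them lie on one side of a sector, with $r$ arbitrarily small. If this side were unstable, it would be the initial arc of $L$ itself, whereas $a_r$ goes to infinity along $L$. So it is stable, and $L$ meets a stable branch in an uncountable set. This contradicts (T).

\medskip
Steps 3 and 4 exclude both possibilities for $q$, and the proposition follows. \cqfd

\section{Crossing and entropy: proof of Proposition \ref{PropCross}}\label{SecCross}

The two steps are versions of arguments of \cite{Ol} and \cite{BW}. Let $L^u$ and $L^s$ be the branches bounding a sector $\Sigma$ of a saddle $p$. We extend the chart of $\Sigma$ to $x<0$ by reflecting the chart of the other sector adjacent to $L^s$.

\medskip\noindent\textbf{Step 1. The branches cross.}
Suppose they do not. Their intersection is countable, so after rescaling the chart we may assume that it contains neither $(1,0)$ nor $(0,1)$. Put
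\[
T=\{0<x\le1,\ 0<y\le1,\ xy\le\tfrac18\}.
\]
By Proposition \ref{PropReturn}, $L^u$ meets $T$. Let $a$ be the infimum of $L^u\cap T$ for the order along $L^u$. It comes after the initial side, so $y(a)>0$. If $x(a)=0$, then $L^u$ passes from $x<0$ to $x>0$ at $a$, which is a crossing. So $a\in T$. The earlier point $F^{-1}(a)$ is not in $T$, so $y(a)>\frac12$ and $x(a)<\frac14$. In the same way $L^s$ has a first point $b$ in $T$, with $x(b)>\frac12$ and $y(b)<\frac14$.

Close the arc of $L^u$ from $p$ to $a$ by the straight segment from $a$ to $p$, and do the same with $L^s$ and $b$. Apart from $p$, the two segments lie in $T$, on opposite sides of the diagonal. We obtain two Jordan curves whose other common points are finitely many points of $L^u\cap L^s$. At $p$ the four arcs come in the order $L^u$, $[p,b]$, $[p,a]$, $L^s$, so the curves cross there. Two Jordan curves on the sphere cross an even number of times. Hence $L^u$ crosses $L^s$, a contradiction.

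\medskip\noindent\textbf{Step 2. The entropy is positive.}
After iterating the crossing point, we find $\eta>0$ and a compact arc $J\subset L^u$ in $W=(-1,1)\times(0,1)$, with one end in $\{x<0\}$ and the other in $\{x>\eta\}$. Choose $n$ such that $F^{-n}(J)=[b_1,b_2]\times\{0\}$ with $0<b_1<b_2<1$. For small $d>0$, the map $F^n$ sends $K_1=[b_1,b_2]\times[0,d]$ into $W$. It sends one vertical side into $\{x<0\}$ and the other into $\{x>\eta\}$.

Take $k$ with $2^{-k}<\min(\eta,d,b_1)$, and put
\[
K_0=[0,2^{-n-k}]\times[0,d],\qquad G=F^{n+k}.
\]
Call a path \emph{full} if it joins the vertical sides of $[0,1]\times[0,d]$ inside this rectangle. A full path has a subpath in $K_0$ whose image under $G$ is full. It also has a subpath in $K_1$ whose image under $F^n$ joins $x=0$ to $x=2^{-k}$ inside $[0,2^{-k}]\times(0,1)$, and whose image under $G$ is therefore full.

By induction, every finite sequence of symbols $0,1$ is the itinerary of an orbit of $G$ through the disjoint compact sets $K_0$ and $K_1$. Hence $\htop(G)\geq\log2$. \cqfd

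\section{The K3 surfaces: proof of Proposition \ref{PropK3}}\label{SecK3}

Put $\alpha_3=\pi/2$ and $a_j(x)=x^2-2x\cos\alpha_j+1$. Equation \eqref{EqK3} reads
\[
x^2y^2z^2-1=\eps'a_1(x)a_2(y)a_3(z),\qquad \eps'=i\eps/4 .
\]
Each $a_j$ has the two simple roots $e^{\pm i\alpha_j}$.

\medskip\noindent\textbf{Step 1. Smoothness.}
For $\eps=0$, the surface is singular only where one coordinate is $0$ and another is $\infty$. By compactness it is enough to work near such a point. The argument is symmetric in the three variables, so let $x$ and $w=1/z$ be small, and write $y=y_1/y_0$ in either affine chart. The equation becomes $E=\eps'P$, where
\[
E=x^2y_1^2-w^2y_0^2,\qquad P=a_1(x)\,a_3(w)\,y_0^2a_2(y_1/y_0).
\]
The field $Z=x\partial_x+w\partial_w$ satisfies $ZE=2E$ and $ZP=\chi P$, where $\chi(x,w)$ is small. At a singular point, $2\eps'P=ZE=\eps'\chi P$. So $P=0$, and $y$ is a root of $a_2$. In the chart $y_0=1$, the derivatives in $x$ and in $y$ then give
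\[
2xy^2=0,\qquad 2x^2y=\eps'a_1(x)a_3(w)a_2'(y)\neq0,
\]
which is impossible. Thus $X=X_{\alpha,\eps}$ is a smooth surface of degree $(2,2,2)$, hence a K3 surface.

\medskip\noindent\textbf{Step 2. The real locus.}
By the implicit function theorem, $X(\R)$ consists of two graphs over $\theta=(\theta_1,\theta_2)$,
\[
T_+:\ \theta_3=-\theta_1-\theta_2+O(\eps),\qquad T_-:\ \theta_3=\pi-\theta_1-\theta_2+O(\eps).
\]
They extend holomorphically, with the same estimates, to $|{\rm Im}\,\theta|<2$. The involution $\iota(x,y,z)=(x,y,-z)$ changes $\Phi$ into $-\Phi$. So it preserves $X$ and exchanges the two tori. On $T_+$ put $\omega=\partial\Phi/\partial\theta_3=1+O(\eps)$, and let $m$ be the form $d\theta_1\wedge d\theta_2/\omega$, normalized to have mass $1$.

\medskip\noindent\textbf{Step 3. The automorphisms.}
The projection $x:X\to\PP^1$ is a genus one fibration. It has two real sections
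\[
s_\pm(x)=\big(x,\ e^{\pm i\alpha_2},\ e^{\mp i\alpha_2}/x\big).
\]
Let $g_2$ act on each smooth fibre by the translation which takes $s_-$ to $s_+$. This is a real birational map of a K3 surface, hence an automorphism \cite{Hu}. Define $g_1$ in the same way from the projection $y$ and the sections $\{x=e^{\pm i\alpha_1},\ xyz=1\}$. A general fibre of $x$ meets a general fibre of $y$ in two points, which gives (i).

The vector field
\[
V=\frac{\partial\Phi}{\partial\theta_3}\,\partial_{\theta_2}-\frac{\partial\Phi}{\partial\theta_2}\,\partial_{\theta_3}
\]
is dual to the residue $1$-form on each smooth fibre of $x$ over $\C^*$. Its flow therefore consists of the translations of that fibre. The involution $\iota$ preserves the fibre and reverses $V$, so $\iota g_2\iota=g_2^{-1}$. The same holds for $g_1$, which gives (ii).

On $T_+$ we have $V=\omega\,\partial_{\theta_2}$ in the coordinates $\theta$, and the two sections are the circles $\theta_2=\pm\alpha_2$. So on each circle $\theta_1={\rm const}$, the map $g_2$ is the flow of $V$ for the time
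\[
\tau(\theta_1)=\int_{-\alpha_2}^{\alpha_2}\frac{d\theta_2}{\omega(\theta_1,\theta_2)}=2\alpha_2+O(\eps).
\]
This holds on the smooth fibres, and on all of $T_+$ by continuity. The map preserves $\theta_1$ and the form $d\theta_2/\omega$ on each circle, hence it preserves $m$. The formula also defines a holomorphic lift on $|{\rm Im}\,\theta|<1$, with the stated estimate and with continuous dependence on $\alpha$. The case of $g_1$ is symmetric, and (iii) follows. \cqfd

\appendix
\section{Appendix. A uniform ping-pong: proof of Proposition \ref{PropLox}}\label{App}

The intersection form on $H^{1,1}(X,\R)$ has signature $(1,19)$, and $e_1^2=e_2^2=0$. On $\{e_1,e_2\}^\perp$, the formula $|u|^2=-u\cdot u$ defines a Euclidean norm. The isotropic vectors $\ell$ with $\ell\cdot e_1=2$ are the
\[
\ell(u)=e_2+u+\tfrac14|u|^2e_1,\qquad\text{and}\qquad \ell(u)\cdot\ell(v)=\tfrac12|u-v|^2 .
\]
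Thus $u$ is a coordinate on the boundary of hyperbolic space, with $e_1$ at infinity, and $(g_1)_*$ acts on $u$ by a Euclidean isometry.

All eigenvalues of $(g_1)_*$ on $H^{1,1}$ therefore have modulus $1$, and so do those on $H^{2,0}$ and $H^{0,2}$. By Kronecker's theorem they are roots of unity of degree at most $22$. So there is a universal integer $k$ such that $h_1=(g_1^k)_*$ is unipotent on $H^2$. It acts by a translation $u\mapsto u+t_1$.

The automorphism group of a K3 surface acts faithfully on $H^2$ \cite{Hu}, and $g_1$ has infinite order, so $t_1\neq0$. Moreover $\frac12|t_1|^2=h_1(e_2)\cdot e_2$ is an integer. Hence $|t_1|\geq\sqrt2$.

Exchanging $e_1$ and $e_2$ replaces $u$ by the coordinate $u'=4u/|u|^2$. In it, $h_2=(g_2^k)_*$ is likewise a translation of length at least $\sqrt2$. The closed balls $B=\{|u|\le2\}$ and $B'=\{|u'|\le2\}$ are the two sides of a round sphere. Since $4\sqrt2>4$,
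\[
h_1^4(B)\subset{\rm int}\,B',\qquad h_2^4(B')\subset{\rm int}\,B .
\]
So $h_1^4h_2^4$ maps $B'$ into its interior. It is therefore a loxodromic isometry and has an eigenvalue greater than $1$. By Yomdin's theorem, $g_1^Ng_2^N$ has positive entropy for $N=4k$. \cqfd

\end{document}
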